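# Integral geometry of isotropic spaces: curvature independence and the quaternionic kinematic formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the algebra of smooth valuations on a Riemannian manifold is canonically isomorphic to its associated graded algebra. Hence the algebra of invariant valuations on an isotropic space depends only on the isotropy group, which answers a question of Solanes and Wannerer. We then prove a single formula that gives the local kinematic formulas of every isotropic space. For Sp(n), Sp(n)U(1) and Sp(n)Sp(1), we obtain the kinematic constants and the structure of the valuation algebra in every dimension.

## 1. Introduction

An *isotropic space* is a Riemannian manifold $M$ of dimension $N\ge2$ with a closed group $\bar G$ of isometries that is transitive on the unit sphere bundle. The stabilizer $G$ of a point $o$ is transitive on the unit sphere $S$ of $V=T_oM$. The invariant curvature measures have a finite basis $(\Phi_p)$, which satisfies *local kinematic formulas* [F1, BFS]:

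$$\int_{\bar G}\Phi_r(K\cap gL,U\cap gU')\,dg=\sum_{p,q}\gamma^r_{pq}\,\Phi_p(K,U)\,\Phi_q(L,U').$$

Taking $U=U'=M$ gives the *global* formulas, which define a coproduct on the space $\mathcal V(M)^{\bar G}$ of invariant valuations. By the fundamental theorem of algebraic integral geometry [BF1, BFS], Poincaré duality identifies the dual of this coproduct with the Alesker product. A central problem of the subject is to determine these structures for all isotropic spaces.

### Previous results

* **Flat spaces.** Beyond $\mathrm{SO}(N)$, the algebra $\mathrm{Val}^G$ and the global formulas are known for $\mathrm U(n)$ [A2, F2, BF2], for $\mathrm{SU}(n)$, $\mathrm G_2$ and $\mathrm{Spin}(7)$ [B2], and for $\mathrm{Spin}(9)$ [KW]. Bernig and Hug [BH] extended the method to $\mathrm O(N)$-covariant tensor valuations.
* **Quaternionic groups.** The remaining connected groups are $\mathrm{Sp}(n)$, $\mathrm{Sp}(n)\mathrm U(1)$ and $\mathrm{Sp}(n)\mathrm{Sp}(1)$. Bernig [B3] computed $\dim\mathrm{Val}_k^G$. To our knowledge, the algebra and the kinematic formulas were known only for $n=1$ [B1] and, at the global level, for $\mathrm{Sp}(2)\mathrm{Sp}(1)$ [BS].
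* **Curved spaces.** The local and global formulas are known for real and complex space forms [BFS] and for $(S^6,\mathrm G_2)$ and $(S^7,\mathrm{Spin}(7))$ [SoW]. In each case $\mathcal V(M)^{\bar G}\cong\mathrm{Val}^G$, and Solanes and Wannerer [SoW] asked whether this always holds. Bernig, Fu, Solanes and Wannerer [BFSW] constructed a canonical copy of $\mathrm{Val}^{\mathrm U(n)}$ on every Kähler manifold. They asked for canonical algebras on quaternionic Kähler manifolds and on manifolds with a $G$-structure.

### New results

Alesker [A3] showed that $\mathcal V(M)$ is a filtered algebra whose associated graded algebra is $\Gamma(\mathrm{Val}(TM))$, the algebra of smooth fields of translation-invariant valuations on the tangent spaces.

**Theorem 1.** *On every Riemannian manifold there is a canonical isomorphism of filtered algebras*
$$T:\Gamma(\mathrm{Val}(TM))\longrightarrow\mathcal V(M).$$
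*It induces the identity on associated graded algebras and commutes with isometries and with restriction to open sets.*

**Corollary.**

1. *For every isotropic space, $\mathcal V(M)^{\bar G}\cong\mathrm{Val}^G$. In suitable bases, the global kinematic formulas of $M$ and of $(V,G\ltimes V)$ have the same constants.*
2. *Every $G$-structure with $G\subset\mathrm O(N)$ determines a canonical embedding of algebras $\mathrm{Val}^G\hookrightarrow\mathcal V(M)$.*

Indeed, an element of $\mathrm{Val}^G$ defines a section of $\mathrm{Val}(TM)$, and in the isotropic case these are exactly the invariant sections. The statement on constants follows from the fundamental theorem.

The other results are stated in full in §§3–5.

* **Theorem 2** expresses the local kinematic formulas of every isotropic space through the classical Fourier transform and an exterior product.
* **Theorem 3** gives a basis of curvature measures and a finite closed expression for all constants $\gamma^r_{pq}$ for the three quaternionic families. This covers $\mathbb H^n$, $\mathbb HP^n$ and $\mathbb HH^n$ for all $n$.
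* **Theorem 4** presents $\mathrm{Val}^{\mathrm{Sp}(n)}$ as an explicit quotient of one algebra, independent of $n$, which is free of rank 16 over a polynomial ring in seven variables. In particular, $\mathrm{Val}^{\mathrm{Sp}(n)}$ is generated by 21 valuations and $\mathrm{Val}^{\mathrm{Sp}(n)\mathrm{Sp}(1)}$ by eight.

Together with the earlier work, this determines the valuation algebra of every simply connected isotropic space with connected group, including the octonionic planes. We do not claim that $T$ is compatible with arbitrary isometric embeddings.

The strategy of simplifying intersections by a Fourier transform comes from [BF1, BH]. Related uses of the classical Fourier transform appear in [FW, GHW], and of double forms in [BFSW].

**Conventions.** Valuations and curvature measures are complex-valued and smooth, that is, given by integrating smooth forms over a set and over its normal cycle. Test sets are compact submanifolds with corners or convex bodies. The group $G$ has total mass one, and $\{g\in\bar G:go\in U\}$ has measure $\operatorname{vol}U$.

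## 2. Proof of Theorem 1

Given a field $p\mapsto\phi_p$, we transport each $\phi_p$ to $M$ by the exponential map. We then substitute for the parameter $p$ a point whose coordinates are themselves valuations. This point is a Riemannian version of the Steiner point.

We use the following facts from [A3].

* $\mathcal V$ is a sheaf of commutative Fréchet algebras with unit $\chi$, topologized as a quotient of the space of forms. Pullback by an open embedding is a homomorphism.
* On a vector space, the translation-invariant elements form the subalgebra $\mathrm{Val}=\bigoplus_{k=0}^N\mathrm{Val}_k$. Each $\mathrm{Val}_k$ is a quotient of the space of $k$-homogeneous translation-invariant forms.
* There are closed ideals $\mathcal V=\mathcal W_0\supset\dots\supset\mathcal W_{N+1}=0$ with $\mathcal W_i\mathcal W_j\subset\mathcal W_{i+j}$. The maps
$$\Xi_k(\mu)_p(K)=\lim_{\varepsilon\downarrow0}\varepsilon^{-k}\mu(\exp_p\varepsilon K),\qquad \mu\in\mathcal W_k,$$
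induce an algebra isomorphism $\bigoplus_k\mathcal W_k/\mathcal W_{k+1}\to\Gamma(\mathrm{Val}(TM))$. In particular $\Xi_0(\mu)_p=\mu(\{p\})$.

For a Fréchet space $E$ and an open set $U\subset\mathbb R^N$, the space $C^\infty(U,E)$ is the completed projective tensor product of $C^\infty(U)$ and $E$. Consequently, smooth maps into a Fréchet quotient of $E$ lift to $E$ [T, Chs. 43, 44, 50].

A *lifting* on $U$ is a continuous unital homomorphism $\sigma:C^\infty(U)\to\mathcal V(U)$ with $\Xi_0\sigma=\mathrm{id}$.

**Lemma 2.1.** *Every open $U\subset\mathbb R^N$ has a lifting $\sigma_0$, and these liftings are compatible with restriction. All liftings on $U$ are parametrized bijectively by $r\in\mathcal W_1(U)^N$, through the finite sum*
$$\sigma_r(f)=\sum_\alpha\sigma_0(\partial^\alpha f)\,r^\alpha/\alpha!.$$

*Proof.* The Steiner point $\mathrm{st}(K)$ is the integral of the position vector against the normalized Gauss curvature measure of $K$. Its coordinates are smooth valuations. For a polynomial $f$, define $\sigma_0(f)=f(\mathrm{st})$ using the Alesker product. This is a homomorphism with $\Xi_0\sigma_0(f)=f$. It commutes with translations and positive dilations.

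We claim that there are translation-invariant curvature measures $\Phi_\alpha$, homogeneous of degree $|\alpha|$, such that
$$\sigma_0(f)(K)=\sum_{|\alpha|\le N}\int\partial^\alpha f\;d\Phi_\alpha(K,\cdot).\tag{2.1}$$
Each term on the right commutes with translations and dilations. Suppose the terms with $|\alpha|<k$ have been chosen so that the remainder $R$ vanishes on polynomials of degree less than $k$. For $|\alpha|=k$, the valuation $R(x^\alpha)$ is then translation invariant and $k$-homogeneous. If $k>N$, it vanishes. Otherwise choose $\Phi_\alpha$ with total mass $R(x^\alpha)/\alpha!$. The new remainder vanishes in degrees at most $k$, and the claim follows by induction.

Formula (2.1) defines a continuous map on $C^\infty(U)$ that commutes with restriction. It is a lifting because polynomials are dense in $C^\infty(U)$.

By the Leibniz rule, $\sigma_r$ is a lifting, and $\sigma_r(x_i)=\sigma_0(x_i)+r_i$. By density, a lifting is determined by the images of the $x_i$. ∎

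For a lifting $\sigma$, the map $f\otimes\mu\mapsto\sigma(f)\mu$ extends to a continuous map
$$\mathrm{ev}_\sigma:C^\infty(U,\mathcal V(U))\to\mathcal V(U).$$

**Lemma 2.2.** *The map $\mathrm{ev}_\sigma$ is an algebra homomorphism, and*
$$\mathrm{ev}_{\sigma_r}(\mu)=\sum_\alpha\mathrm{ev}_{\sigma_0}(\partial_p^\alpha\mu)\,r^\alpha/\alpha!.\tag{2.2}$$
*This expression commutes with restriction to open subsets. If $\mu_p\in\mathcal W_k$ for all $p$, then $\mathrm{ev}_\sigma(\mu)\in\mathcal W_k$ and*
$$\Xi_k(\mathrm{ev}_\sigma\mu)_p=\Xi_k(\mu_p)_p.\tag{2.3}$$

*Proof.* All statements hold for elementary tensors and extend by continuity. For the last one, note that $\mathcal W_k$ is closed and that $\mu\mapsto\Xi_k(\mu)_p(K)$ is continuous on it by the Banach–Steinhaus theorem. ∎

Call an open set $U\subset M$ *small* if it lies in a strongly convex coordinate neighborhood. For $p\in U$, the inverse exponential map $\log_p:U\to T_pM$ is an open embedding. Let $\mathrm{st}_p$ be the Steiner point of $T_pM$, and put
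$$F_p=\log_p^*\mathrm{st}_p\in\mathcal V(U)\otimes T_pM.$$
Call $\sigma$ *centered* if $\mathrm{ev}_\sigma$ annihilates the components of $F$ in a smooth frame. This does not depend on the frame, because $\mathrm{ev}_\sigma(f\mu)=\sigma(f)\,\mathrm{ev}_\sigma(\mu)$.

**Lemma 2.3.** *Every small set has exactly one centered lifting.*

*Proof.* Work in coordinates and put $E(r)=\mathrm{ev}_{\sigma_r}(F)$. We have $F_p(\{q\})=\log_pq$. This vanishes at $p=q$, and its derivative in $p$ there is $-\mathrm{Id}$. By (2.2) and (2.3), $E$ is a polynomial in $r$ whose constant term lies in $\mathcal W_1^N$ and whose linear coefficient is $-\mathrm{Id}$ modulo $\mathcal W_1$. Here the exponent $N$ denotes $N$-tuples.

Thus $r\mapsto r+E(r)$ preserves $\mathcal W_1^N$. It sends tuples congruent modulo $\mathcal W_j$ to tuples congruent modulo $\mathcal W_{j+1}$. Since $\mathcal W_{N+1}=0$, it has exactly one fixed point. ∎

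Now let $\phi\in\Gamma(\mathrm{Val}(TM))$. On a small set, $\phi_p$ can be represented by forms depending smoothly on $p$. Hence $p\mapsto\log_p^*\phi_p$ belongs to $C^\infty(U,\mathcal V(U))$. With $\sigma$ the centered lifting, define
$$T_U(\phi)=\mathrm{ev}_\sigma\bigl(p\mapsto\log_p^*\phi_p\bigr).$$
This is a composition of unital algebra homomorphisms, and it involves no choice of coordinates. By Lemmas 2.2 and 2.3, it commutes with restriction and with isometries. The maps $T_U$ therefore glue to a homomorphism $T$.

If $\phi$ has degree $k$, then $\log_p^*\phi_p\in\mathcal W_k$ and $\Xi_k(\log_p^*\phi_p)_p=\phi_p$. By (2.3), $T\phi\in\mathcal W_k$ and $\Xi_kT\phi=\phi$. As the filtration is finite, $T$ is an isomorphism. ∎

## 3. A local kinematic formula for every isotropic space

Let $\Lambda$ be the complex exterior algebra on generators $\theta^a_r$, where $a=1,2$ and $1\le r\le N$. We regard them as the components of two vectors $\theta^1,\theta^2$ and give each degree $\frac12$. The group $\mathrm O(N)$ acts on the lower index and $\mathrm{SL}_2$ on the upper one. Let $(\cdot|\cdot)$ be the Hermitian product, linear in the second slot, for which the monomials are orthonormal.

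Identify a symmetric bilinear form $h$ with $\sum h_{rs}\theta^1_r\theta^2_s$. The first fundamental theorem for $\mathrm{SL}_2$ [GW] and polarization give:

$$\text{the }\mathrm{SL}_2\text{-invariants of degree }k\text{ are spanned by the powers }h^k,\ h>0.\tag{3.1}$$

For a subspace $E$ with orthonormal basis $(e_r)$, put $\Omega_E=\prod_r\langle e_r,\theta^1\rangle\langle e_r,\theta^2\rangle$. Write $\Omega_y=\Omega_{\mathbb Ry}$. Then
$$\Omega_E\,\Omega_{E'}=[E,E']^2\,\Omega_{E+E'},\tag{3.2}$$
where $[E,E']\in[0,1]$ is the volume spanned by the union of orthonormal bases of $E$ and $E'$.

Let $\mathcal E$ be the finite-dimensional algebra of $G$-equivariant maps $S\to\Lambda$, with the pointwise product. It inherits the Hermitian product $(b|b')=(b(y)|b'(y))$. Let $\mathcal E_k$ consist of those $b$ for which each $b(y)$ is $\mathrm{SL}_2$-invariant, of degree $k$, and divisible by $\Omega_y$.

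Let $K$ be a smooth domain with outer normal $y$ and second fundamental form $\mathrm{II}$. Put $C_0(K,U)=\operatorname{vol}(K\cap U)$. For $1\le k\le N$, define $C_k(K,U)\in\mathcal E_k$ by
$$(b\,|\,C_k(K,U))=\frac1{|S|\,(k-1)!}\int_{\partial K\cap U}\bigl(b(y)\,\big|\,\Omega_y\,\mathrm{II}^{k-1}\bigr),\qquad b\in\mathcal E.\tag{3.3}$$
On $M$, tangent spaces are identified with $V$ by elements of $\bar G$.

**Lemma 3.1.** *The coordinates of $C_k$ in a basis of $\mathcal E_k$ form a basis of the invariant curvature measures of degree $N-k$ on $V$. For a polytope with normal cones $N_F$,*
$$(b\,|\,C_k(K,U))=\frac1{|S|}\sum_{\operatorname{codim}F=k}\operatorname{vol}(F\cap U)\int_{N_F\cap S}(b(y)\,|\,\Omega_{F^\perp})\,dy.\tag{3.4}$$

*Proof.* A translation-invariant form of bidegree $(N-k,k-1)$ on $V\times S$ pulls back to $\partial K$ as a linear combination of the $(k-1)$-minors of $\mathrm{II}$. The coefficients are arbitrary smooth functions of $y$. So the right side of (3.3), with arbitrary smooth $b$, gives all translation-invariant curvature measures of degree $N-k$. For an invariant one, we may average $b$ over $G$ and project it to $\mathcal E_k$. By (3.1) applied to $y^\perp$, a nonzero $b\in\mathcal E_k$ gives a nonzero curvature measure.

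In terms of principal curvatures and directions,
$$\mathrm{II}^{k-1}/(k-1)!=\sum_{|J|=k-1}\ \prod_{r\in J}\kappa_r\Omega_{e_r}.$$
The usual expression of the normal cycle through generalized principal curvatures [Z] now gives (3.4), since these are $0$ along $F$ and $\infty$ along $F^\perp\cap y^\perp$. ∎

For $0<\alpha<N$, define $\mathcal F_\alpha:\mathcal E\to\mathcal E$ by the identity of tempered distributions
$$\int_Ve^{\mathrm i\langle\xi,x\rangle}|x|^{\alpha-N}b(x/|x|)\,dx=|\xi|^{-\alpha}(\mathcal F_\alpha b)(\xi/|\xi|).$$
By Fourier inversion, $\mathcal F_\alpha$ is invertible. On even functions, its inverse is $(2\pi)^{-N}\mathcal F_{N-\alpha}$.

**Theorem 2.** *In any isotropic space, write $C_k=C_k(K,U)$ and $C_l'=C_l(L,U')$. For $1\le j\le N$,*
$$\int_{\bar G}C_j(K\cap gL,U\cap gU')\,dg=C_0C_j'+C_jC_0'+\sum_{\substack{k+l=j\\k,l\ge1}}\lim_{z\downarrow0}\mathcal F_{j-z}^{-1}\bigl(\mathcal F_{k-z}C_k\cdot\mathcal F_lC_l'\bigr).$$
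*Each limit exists, and for $j<N$ one may set $z=0$.*

The case $j=N$ is the principal kinematic formula, since in flat space $C_N(K,V)=\chi(K)\Omega_V$.

*Proof.* Howard's transfer principle, in the form proved in [BFS, §2], says that the local kinematic formulas of $M$ and $V$ agree when curvature measures are identified through the Levi-Civita connection. This is the identification used in (3.3). So let $M=V$. Kinematic formulas are known to exist, and curvature measures are determined by their values on full-dimensional polytopes. It therefore suffices to treat such polytopes.

*Step 1: translations.* Define $\Lambda$-valued measures on $V$ by
$$m_k(K,U)=\sum_{\operatorname{codim}F=k}\operatorname{vol}(F\cap U)\,\Omega_{F^\perp}\,\mathcal H^k|_{N_F}.$$
For $k\ge1$, polar coordinates and (3.4) give
$$\int_Gm_k(gK,gU)\,dg=|x|^{k-N}C_k(x/|x|)\,dx.\tag{3.5}$$

For almost every $x_0$, the faces of $K\cap(L+x_0)$ are the nonempty transversal intersections $F\cap(F'+x_0)$, with normal cones $N_F+N_{F'}$. Their volumes inside $U\cap(U'+x_0)$ integrate over $x_0$ to
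$$[F^\perp,F'^\perp]\operatorname{vol}(F\cap U)\operatorname{vol}(F'\cap U');$$
see [SW, §5.2]. The convolution of the Lebesgue measures on $N_F$ and $N_{F'}$ is $[F^\perp,F'^\perp]^{-1}$ times Lebesgue measure on their sum. With (3.2), this yields
$$\int_Vm_j\bigl(K\cap(L+x_0),U\cap(U'+x_0)\bigr)\,dx_0=\sum_{k+l=j}m_k(K,U)*m_l(L,U').\tag{3.6}$$
Here the convolution is taken face by face, and nontransversal pairs contribute zero.

Apply (3.6) to $gK$ and $g'L$, and integrate over $G\times G$. By (3.5), the left side has density $|x|^{j-N}$ times the kinematic integral, evaluated at $x/|x|$. The terms with $k=0$ or $l=0$ give $C_0C_j'+C_jC_0'$.

*Step 2: regularization.* Fix $k,l\ge1$ and $\varphi\in C_c^\infty(V)$. For $0\le z\le\frac12$ and $\varepsilon\ge0$, let $I(z,\varepsilon)$ be the average over $G\times G$ of
$$\iint|x|^{-z}e^{-\varepsilon(|x|^2+|x'|^2)}\varphi(x+x')\,dm_k(gK,gU)(x)\,dm_l(g'L,g'U')(x').$$
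We need $I(0,0)$. For a pair of faces with normal spaces $E,E'$,
$$[E,E']^2\int_E\int_{E'}\max(1,|x|^{-1/2})\,|\varphi(x+x')|\le\int_{E+E'}|\varphi|+\int_{E\cap\{|x|\le1\}}|x|^{-1/2}\int_{E'}|\varphi(x+x')|.$$
The right side is bounded independently of $E$ and $E'$. By dominated convergence, $I$ is continuous.

*Step 3: Fourier transform.* Write $\varphi(x)=\int e^{\mathrm i\langle\xi,x\rangle}\check\varphi(\xi)\,d\xi$. Let $\rho_\varepsilon$ be $(2\pi)^{-N}$ times the Fourier transform of $e^{-\varepsilon|x|^2}$, a Gaussian approximate identity. For $\varepsilon>0$, Fubini's theorem and (3.5) give
$$I(z,\varepsilon)=\int\bigl(\rho_\varepsilon*|\xi|^{z-k}\mathcal F_{k-z}C_k\bigr)\bigl(\rho_\varepsilon*|\xi|^{-l}\mathcal F_lC_l'\bigr)\,\check\varphi\,d\xi.$$
For $0<\alpha<N$ we have $\rho_\varepsilon*|\xi|^{-\alpha}\le c|\xi|^{-\alpha}$, and by scaling $c$ is independent of $\varepsilon$. For $z>0$, the function $|\xi|^{z-j}\check\varphi$ is integrable. Letting $\varepsilon\to0$ and transforming back, we obtain
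$$I(z,0)=\int|x|^{j-z-N}\,\mathcal F_{j-z}^{-1}\bigl(\mathcal F_{k-z}C_k\cdot\mathcal F_lC_l'\bigr)(x/|x|)\,\varphi(x)\,dx.$$
This converges to $I(0,0)$ for every $\varphi$. Since $\mathcal E$ is finite-dimensional, the limit in the theorem exists and has the required value. ∎

**Remark (tensor valuations).** Let $\varrho$ be a finite-dimensional representation of $G$. Inserting the weight $\varrho(g)$ in (3.5) defines a matrix-valued curvature measure $C_k^\varrho$ on $V$. With the weight $\varrho(g)\otimes\varrho'(g')$, the same proof gives the same formula for the integral of $C_j^{\varrho\otimes\varrho'}(K\cap gL,U\cap gU')(1\otimes\varrho'(g))$. These are local versions, for all ranks and all $G$, of the integrals studied in [BH].

## 4. The quaternionic kinematic constants

Let $V=\mathbb H^n$ and $N=4n$. Let $I_1,I_2,I_3=I_1I_2$ be the standard complex structures, which commute with $\mathrm{Sp}(n)$, and put $I_0=\mathrm{Id}$. Indices range over $i\in\{1,2,3\}$, $\mu\in\{0,\dots,3\}$ and $a,b\in\{1,2\}$. The symbols $\epsilon^{ab}$ and $\epsilon_{ijk}$ are alternating, with $\epsilon^{12}=\epsilon_{123}=1$, and $\epsilon$ is the matrix $(\epsilon^{ab})$.

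For $y\in S$, put $\eta^a=\theta^a-\langle y,\theta^a\rangle y$. The following maps $S\to\Lambda$ are $\mathrm{Sp}(n)$-equivariant:
$$t=\langle\eta^1,\eta^2\rangle,\qquad X_i^{ab}=X_i^{ba}=\langle I_i\eta^a,\eta^b\rangle,\qquad\psi_\mu^a=\langle I_\mu y,\theta^a\rangle.\tag{4.1}$$

Let $P$ be the free supercommutative algebra on ten even symbols $t,X_i^{ab}$ of degree $1$ and six odd symbols $\psi_i^a$ of degree $\frac12$. Put $\tilde P=P[\psi_0^1,\psi_0^2]$. Then (4.1) defines a homomorphism $\pi_n:\tilde P\to\mathcal E$, where $G=\mathrm{Sp}(n)$. The group $\mathrm{SL}_2$ acts on upper indices, and $\mathrm{Sp}(1)$ acts through $\mathrm{SO}(3)$ on the index $i$.

### The kernel of $\pi_n$

Put
$$\tau=t-\sum_i\psi_i^1\psi_i^2,\qquad Y_i^{ab}=X_i^{ab}-\sum_{j,k}\epsilon_{ijk}\psi_j^a\psi_k^b,\qquad Z=\begin{pmatrix}Y_2+\mathrm iY_3&\tau\epsilon-\mathrm iY_1\\-\tau\epsilon-\mathrm iY_1&Y_2-\mathrm iY_3\end{pmatrix}.$$
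The matrix $Z$ is symmetric of size four. Its ten entries $Z_{AB}$, $A\le B$, can replace $t,X$ as free generators.

Under $Z\mapsto gZg^{\mathsf T}$, the ring $\mathbb C[Z]$ is the sum of irreducible $\mathrm{GL}_4$-modules $\mathbb C[Z]_\lambda$ of highest weight $2\lambda$, one for each partition $\lambda$ with at most four parts [GW]. Let $P_\lambda$ and $\tilde P_\lambda$ be the tensor products of $\mathbb C[Z]_\lambda$ with the respective exterior algebras.

Give $\tilde P$ the Fischer product: the monomials in $Z_{AA}/4$, $Z_{AB}/\sqrt8$ $(A<B)$ and $\psi_\mu^a$ are orthogonal, and the squared norm of a monomial is the product of the factorials of its exponents. Define
$$c_\lambda=\prod_{i=1}^4\prod_{j=1}^{\lambda_i}\Bigl(n-j+\frac{i-1}2\Bigr).$$

Let $J_n\subset P$ be the ideal generated by $(x^{\mathsf T}Zx)^n$, $x\in\mathbb C^4$. Put $\Pi=\prod_i\psi_i^1\psi_i^2$. For $f\in P$ written in the variables $Z,\psi$, let $\ell_n(f)$ be the coefficient of $\Pi$ in
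$$\det\Bigl(\tfrac{1+\delta_{AB}}2\,\frac{\partial}{\partial Z_{AB}}\Bigr)^{n-1}f\,\Big|_{Z=0}.$$

**Lemma 4.1.**

1. *The map $\pi_n$ is onto, and $(\pi_np\,|\,\pi_nf)=c_\lambda(p|f)$ for $p\in\tilde P_\lambda$ and $f\in\tilde P$.*
2. *We have $P\cap\ker\pi_n=\bigoplus_{\lambda_1\ge n}P_\lambda=J_n$.*
3. *For $f\in P$, the coefficient of $\Omega_{y^\perp}$ in $\pi_nf$ is a fixed nonzero multiple of $\ell_n(f)$.*

*Proof.* Fix $y$ and put $m=n-1$. Let $W$ be the quaternionic orthogonal complement of $y$, and let $\vartheta^a$ be the $W$-component of $\theta^a$. Evaluation at $y$ identifies $\mathcal E$ with the exterior algebra on the $\psi_\mu^a$, tensored with the $\mathrm{Sp}(m)$-invariants in the $\vartheta^a$. Since $\eta^a=\sum_i\psi_i^aI_iy+\vartheta^a$, the images of $\tau$ and $Y_i^{ab}$ are $\langle\vartheta^1,\vartheta^2\rangle$ and $\langle I_i\vartheta^a,\vartheta^b\rangle$.

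On the complex space $(W,I_1)$, consider the symplectic form $\varpi=\langle I_2\cdot,\cdot\rangle+\mathrm i\langle I_3\cdot,\cdot\rangle$. Then $\pi_nZ$ is the $\varpi$-Gram matrix of $\vartheta^1,\vartheta^2,I_2\vartheta^1,I_2\vartheta^2$. Write the coordinates of these four vectors in a unitary symplectic basis as $\sqrt2\,\zeta_{rA}$, where $1\le r\le2m$. The $\zeta_{rA}$ are orthonormal generators, spanning four copies of the standard representation, and
$$\pi_nZ_{AB}=2\sum_{r=1}^m(\zeta_{rA}\zeta_{m+r,B}+\zeta_{rB}\zeta_{m+r,A}).$$
The first fundamental theorem for the symplectic group [GW] gives surjectivity.

For a symmetric matrix $R$, put $e_R=\exp(\frac14\operatorname{tr}RZ)$. Then
$$\pi_ne_R=\prod_{r=1}^m\exp\Bigl(\sum_{A,B}R_{AB}\zeta_{rA}\zeta_{m+r,B}\Bigr).\tag{4.2}$$
Up to sign, the coefficients of each factor are the minors of $R$. The top coefficient of (4.2) is therefore a nonzero constant times $(\det R)^m$, which proves (3). Moreover,
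$$(e_R|e_{R'})=e^{\operatorname{tr}\bar RR'},\qquad(\pi_ne_R\,|\,\pi_ne_{R'})=\det(1+\bar RR')^m.$$

Write the first expression as $\sum_\lambda K_\lambda$, according to the decomposition of $\mathbb C[Z]$. The Faraut–Korányi formula [FK] states that
$$\det(1-\bar RR')^{-\nu}=\sum_\lambda\ \prod_i\Bigl(\nu-\frac{i-1}2\Bigr)_{\lambda_i}K_\lambda,$$
with rising factorials. Taking $\nu=-m$ and replacing $R'$ by $-R'$ shows that the second expression is $\sum c_\lambda K_\lambda$. This proves (1).

Finally, $c_\lambda=0$ exactly when $\lambda_1\ge n$. The powers $(x^{\mathsf T}Zx)^n$ span $\mathbb C[Z]_{(n)}$. By [Ab], the ideal generated by $\mathbb C[Z]_\lambda$ is the sum of the components whose diagrams contain $\lambda$. This proves (2). ∎

### The Fourier transform

Now use the generators $\psi_\mu^a$ together with
$$\tilde t=t+\psi_0^1\psi_0^2,\qquad\tilde X_i^{ab}=X_i^{ab}+\psi_0^a\psi_i^b+\psi_0^b\psi_i^a.$$
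The images of $\tilde t$ and $\tilde X_i^{ab}$ are $\langle\theta^1,\theta^2\rangle$ and $\langle I_i\theta^a,\theta^b\rangle$, which do not depend on $y$. The $\psi_\mu^a$ are linear in $y$. Let $\partial_{\mu a}=\partial/\partial\psi_\mu^a$ in these coordinates. By the chain rule, the Euclidean Laplacian in $y$ is
$$\Delta=-\tilde t\sum\epsilon^{ab}\partial_{\mu a}\partial_{\mu b}-2\sum\tilde X_i^{ab}\partial_{0a}\partial_{ib}-\sum\epsilon_{ijk}\tilde X_k^{ab}\partial_{ia}\partial_{jb}.$$
For a monomial $f$ in these coordinates with $2d$ odd factors, so that $d\le4$, define
$$\mathcal F_\alpha f=\frac{2^\alpha\pi^{N/2}}{\Gamma(\frac{N-\alpha}2+d)}\sum_{h=0}^d\frac{(-1)^{d-h}\,\Gamma(\frac\alpha2+d-h)}{4^h\,h!}\,\Delta^hf.\tag{4.3}$$

**Lemma 4.2.** *On even elements of $\tilde P$, we have $\pi_n\mathcal F_\alpha=\mathcal F_\alpha\pi_n$.*

*Proof.* Regard $b=\pi_nf$ as a homogeneous polynomial of degree $2d$ on $V$, and put $\beta=\frac{N-\alpha}2+d$. We must transform
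$$b(x)|x|^{-2\beta}=\Gamma(\beta)^{-1}\int_0^\infty s^{\beta-1}b(x)e^{-s|x|^2}\,ds.$$
The transform of $b\,e^{-s|x|^2}$ is $(\pi/s)^{N/2}e^{-|\xi|^2/4s}(e^{\Delta/4s}b)(\mathrm i\xi/2s)$. Expanding $e^{\Delta/4s}$ and integrating over $s$ at $|\xi|=1$ gives (4.3). ∎

Let $G'=1$, $\mathrm{SO}(2)$ or $\mathrm{SO}(3)$, according as $G=\mathrm{Sp}(n)$, $\mathrm{Sp}(n)\mathrm U(1)$ or $\mathrm{Sp}(n)\mathrm{Sp}(1)$. The groups $\mathrm{SL}_2$ and $\mathrm{Sp}(1)$ commute with $\mathrm{Sp}(m)$, so they act on $Z$ through $\mathrm{GL}_4$ and preserve each $P_\lambda$.

Choose homogeneous orthonormal bases of the spaces $\psi_0^1\psi_0^2\,P_\lambda^{\mathrm{SL}_2\times G'}$ with $\lambda_1<n$, and let $\mathcal B$ be their union. For $p\in\mathcal B$ of type $\lambda$ and degree $|p|$, put
$$\Phi_p=c_\lambda^{-1}\,(\pi_np\,|\,C_{|p|}).$$
By (3.3), this is an explicit curvature integral.

**Theorem 3.** *Let $M$ be an isotropic space with isotropy group $\mathrm{Sp}(n)$, $\mathrm{Sp}(n)\mathrm U(1)$ or $\mathrm{Sp}(n)\mathrm{Sp}(1)$. The volume and the $\Phi_p$, $p\in\mathcal B$, form a basis of the invariant curvature measures. The kinematic integral of $\Phi_r$ is*
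$$\Phi_r\otimes\mathrm{vol}+\mathrm{vol}\otimes\Phi_r+\sum_{|p|+|q|=|r|}\gamma^r_{pq}\,\Phi_p\otimes\Phi_q,$$
*where*
$$\gamma^r_{pq}=(2\pi)^{-4n}\lim_{z\downarrow0}\Bigl(r\ \Big|\ \mathcal F_{4n-|r|+z}\bigl(\mathcal F_{|p|-z}\,p\cdot\mathcal F_{|q|}\,q\bigr)\Bigr).$$
*This expression is computed in the free algebra $\tilde P$, using (4.3) and the Fischer product.*

*Proof.* By Lemma 4.1, the elements $\pi_np$ with $|p|=k$ form an orthogonal basis of $\mathcal E_k$, with squared norms $c_\lambda$. Hence $C_k=\sum_{|p|=k}\Phi_p\,\pi_np$, and Lemma 3.1 gives the basis statement.

Insert this expansion in Theorem 2 and apply Lemma 4.2. Then pair with $\pi_nr$, using Lemma 4.1(1). The limits exist term by term because the values of $C_k$ span $\mathcal E_k$. ∎

## 5. The quaternionic valuation algebras

Define odd derivations $Q_1,Q_2$ of $P$ by
$$Q_at=0,\qquad Q_a\psi_i^b=X_i^{ab},\qquad Q_aX_i^{bc}=-t\,(\epsilon^{ab}\psi_i^c+\epsilon^{ac}\psi_i^b).\tag{5.1}$$
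Put
$$\mathcal A=\ker Q_1\cap\ker Q_2,\qquad D=Q_1Q_2+t.$$
In this section $\partial_{ia}=\partial/\partial\psi_i^a$ is taken at fixed $t,X$. With repeated indices summed, define symmetric $3\times3$ matrices $s,u,v$ and scalars $\delta,w$:
$$\begin{aligned}
s_{ij}&=D(\psi_i^1\psi_j^2+\psi_j^1\psi_i^2),&&\deg s=2,\\
\delta&=D(\epsilon_{ijk}\epsilon^{ac}\epsilon^{bd}X_i^{ab}\psi_j^c\psi_k^d),&&\deg\delta=3,\\
u_{ij}&=D(\epsilon^{ab}\partial_{ia}\partial_{jb}\Pi),&&\deg u=3,\\
v_{ij}&=D\bigl((\epsilon_{jkl}X_i^{ab}+\epsilon_{ikl}X_j^{ab})\partial_{ka}\partial_{lb}\Pi\bigr),&&\deg v=4,\\
w&=D\Pi,&&\deg w=4.
\end{aligned}$$

**Theorem 4.**

1. *We have $\mathcal A=\mathbb C\oplus D(P^{\mathrm{SL}_2})$. This algebra is a free module over the polynomial ring $\mathbb C[t,s_{ij}]$, with the sixteen-element basis*
$$1,\quad\delta,\quad u_{ij},\quad v_{ij},\quad w,\quad\delta w\qquad(i\le j).$$
2. *The algebra $\mathcal A^{\mathrm{SO}(3)}$ is a free module over the polynomial ring $\mathbb C[t,\operatorname{tr}s,\delta,\operatorname{tr}(s^2)]$, with basis $1,\ \operatorname{tr}u,\ \operatorname{tr}v,\ w,\ \operatorname{tr}(su)$.*
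3. *For every $n\ge1$ there is an $\mathrm{SO}(3)$-equivariant isomorphism of graded algebras $\mathrm{Val}^{\mathrm{Sp}(n)}\cong\mathcal A/\mathcal I_n$, where*
$$(\mathcal I_n)_k=\begin{cases}\mathcal A_k\cap J_n,&k<4n,\\ \{Df:\ f\in P^{\mathrm{SL}_2}_{4n-1},\ \ell_n(f)=0\},&k=4n,\\ \mathcal A_k,&k>4n.\end{cases}$$
*For each of the three quaternionic groups, $\mathrm{Val}^G\cong\mathcal A^{G'}/\mathcal I_n^{G'}$.*

### Step 1: double forms

A *double form* is a smooth map $f:S\to\Lambda$ such that $f(y)$ lies in the algebra generated by the components of $\eta^1,\eta^2$. Using the Levi-Civita connection of $S$ and an orthonormal frame $(e_r)$, define odd derivations
$$Q_a=\sum_r\langle e_r,\theta^a\rangle\nabla_{e_r}.$$
The spherical Hessian of a linear function $h$ is $-h$ times the metric. Hence
$$Q_ay=\eta^a,\qquad Q_a\eta^b=-\epsilon^{ab}\,t\,y,\qquad Q_at=0.$$
Applied to (4.1), these rules give (5.1). Thus $\pi_n$ commutes with $Q_a$ and with $D=Q_1Q_2+t$.

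Let $E_{ab}\in\mathfrak{gl}_2$ be the derivation that replaces the upper index $b$ by $a$. Checking on generators, both in $P$ and on double forms, gives
$$Q_1^2=-tE_{12},\qquad Q_2^2=tE_{21},\qquad Q_1Q_2+Q_2Q_1=t(E_{11}-E_{22}).\tag{5.2}$$
Also $[E_{12},Q_2]=Q_1$ and $[E_{21},Q_1]=Q_2$.

Let $f,f'$ be $\mathrm{SL}_2$-invariant. Then $Df=\frac12(Q_1Q_2-Q_2Q_1)f+tf$ is invariant. Moreover $Q_1Df=-tE_{12}Q_2f+tQ_1f=0$, and likewise $Q_2Df=0$. Therefore
$$D(f\,Df')=Df\,Df'.\tag{5.3}$$
It follows that $\mathcal A':=\mathbb C\oplus D(P^{\mathrm{SL}_2})$ is a subalgebra of $\mathcal A$.

Write $\int f$ for the integral over $S$ of the coefficient of $\Omega_{y^\perp}$. The divergence theorem gives $\int Q_af=0$ for every double form. Integrating by parts twice gives $\int f\,Df'=\int f'\,Df$ for $\mathrm{SL}_2$-invariant $f,f'$.

For a function $h$, the form $Dh$ is $\nabla^2h+h\cdot\mathrm{metric}$. For an $\mathrm{SL}_2$-invariant double form $f$, define
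$$\phi_f(K)=\int f\,e^{Dh_K},$$
where $h_K$ is the support function of a smooth, positively curved convex body $K$.

Recall that the Bernig–Fu convolution [BF1] has unit $\mathrm{vol}$ and satisfies $\phi*\mathrm{vol}(\cdot+L)=\phi(\cdot+L)$ for such bodies $L$. The next lemma is a version of results in [BB, BF1]. We prove it in our notation.

**Lemma 5.1.** *Let $f,f'$ be $\mathrm{SL}_2$-invariant, $G$-equivariant double forms, with $\deg f=k-1$ and $1\le k\le N$.*

1. *The $\phi_f$ are exactly the elements of $\mathrm{Val}^G_{N-k}$.*
2. *If $k<N$, then $\phi_f=0$ if and only if $Df=0$.*
3. *We have $\phi_f*\phi_{f'}=\phi_{f\,Df'}$.*

*Proof.* (1) Parametrize the normal cycle by the normal vector. A translation-invariant form of bidegree $(N-k,k-1)$ then pulls back to a combination of the $(N-k)$-minors of $Dh_K$, with arbitrary smooth coefficients. Such a combination is the top coefficient of $f\,e^{Dh_K}$ for a double form $f$, and conversely. We may project $f$ to its $\mathrm{SL}_2$-invariant part and average over $G$.

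(2) Support functions of smooth, positively curved bodies span $C^\infty(S)$. By polarization, $\phi_f=0$ if and only if
$$0=\int f\,Dh_1\cdots Dh_{N-k}=\int h_1\,Df\,Dh_2\cdots Dh_{N-k}$$
for all smooth $h_i$. This says that $Df\,Dh_2\cdots Dh_{N-k}$ vanishes pointwise. At a given point the $Dh_i$ are arbitrary symmetric forms. By (3.1), their products span the invariants of complementary degree. The exterior pairing is perfect on invariants, so the condition is equivalent to $Df=0$.

(3) The first variation of volume gives
$$\operatorname{vol}(K+L)-\operatorname{vol}K=\int_0^1\!\!\int h_L\,e^{Dh_K+\varepsilon Dh_L}\,d\varepsilon.$$
So the component of degree $N-l$ of $\mathrm{vol}(\cdot+L)$ is $\phi_{f_L}$, where $f_L=h_L(Dh_L)^{l-1}/l!$. By (5.3), $Df_L=(Dh_L)^l/l!$. Since $h_{K+L}=h_K+h_L$, comparing degrees in $\phi_f(K+L)$ gives $\phi_f*\phi_{f_L}=\phi_{f\,Df_L}$.

Average this identity over the bodies $gL$, $g\in G$. By Alesker's solution of McMullen's conjecture [A1], the averages of the $\phi_{f_L}$ span $\mathrm{Val}^G_{N-l}$. By (2), $Df'$ depends only on $\phi_{f'}$; for $l=N$ it vanishes for degree reasons. This proves (3). ∎

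### Step 2: the quotient map

Define
$$\Theta_n:\mathcal A'\to(\mathrm{Val}^{\mathrm{Sp}(n)},*),\qquad1\mapsto\mathrm{vol},\quad Df\mapsto\phi_{\pi_nf}.$$
To see that this is well defined, suppose $Df=0$ in $P$, with $\deg f=k-1$. If $k<4n$, then $\phi_{\pi_nf}=0$ by Lemma 5.1(2). If $k>4n$, then $\pi_nf=0$.

Suppose $k=4n$. Let $e(\nu)$ be the top coefficient of $e^t\pi_\nu f$ on the sphere of $\mathbb H^\nu$. Up to the volume of that sphere, it is the value of $\phi_{\pi_\nu f}$ on the unit ball. Hence $e(\nu)=0$ for $\nu>n$.

On the other hand, $e(\nu)$ is a polynomial in $\nu\ge1$. Indeed, splitting $W$ into quaternionic lines as in (4.2) shows that the top coefficient of $e^{\tau+\operatorname{tr}RZ}$ on $W$ is $p(R)^{\nu-1}$. Here $p$ is a fixed polynomial with $p(0)=1$, so the Taylor coefficients of $p^{\nu-1}$ are polynomials in $\nu$. It follows that $e(n)=0$. As $\phi_{\pi_nf}$ is a multiple of $\chi$, it vanishes.

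By (5.3) and Lemmas 4.1 and 5.1, $\Theta_n$ is a surjective equivariant homomorphism. Its kernel is given by the formula for $\mathcal I_n$, with $\mathcal A'$ in place of $\mathcal A$.

The Alesker–Fourier transform commutes with $\mathrm O(N)$, reverses degrees, and exchanges convolution and product on even valuations [A2, BF1]. Composing with it proves part (3) for $\mathcal A'$.

For $n>k$, the ideal $J_n$ vanishes in degree $k$. Thus $\mathcal A'_k\cong\mathrm{Val}_k^{\mathrm{Sp}(n)}$. Bernig's dimension formulas [B3, Theorems 1.1 and 1.2] now give the Hilbert series of $\mathcal A'$ and $\mathcal A'^{\,\mathrm{SO}(3)}$, respectively:
$$\frac{1-3x+6x^2-3x^3+x^4}{(1-x)^7(1+x)^3}=\frac{1+7x^3+7x^4+x^7}{(1-x)(1-x^2)^6},\tag{5.4}$$
$$\frac{1+x^3+2x^4+x^5}{(1-x)(1-x^2)(1-x^3)(1-x^4)}.\tag{5.5}$$

### Step 3: freeness

All proposed generators, including $t=D1$, belong to $\mathcal A'$. The series (5.4) and (5.5) are those of the free modules claimed in (1) and (2). It therefore suffices to prove independence. After dividing a relation by a power of $t$, it suffices to do so modulo $t$.

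Modulo $t$ we have $Q_a=X_i^{ab}\partial_{ib}$, and direct computation gives
$$s_{ij}=2X_i^{12}X_j^{12}-X_i^{11}X_j^{22}-X_i^{22}X_j^{11},\qquad\delta=-6\det(X^{11},X^{12},X^{22}).$$
Thus $s$ is the Gram matrix of three vectors in a nondegenerate three-dimensional quadratic space. Its six entries are algebraically independent.

Choose traceless $2\times2$ matrices $\gamma_i$ with $\gamma_i^2=-1$ and $\gamma_1\gamma_2=\gamma_3$. Specialize to $X_i=x_i\epsilon\gamma_i$, where the $x_i$ are nonzero numbers. Then $s=-2\operatorname{diag}(x_1^2,x_2^2,x_3^2)$, and $\delta$ is a nonzero multiple of $x_1x_2x_3$.

Put $b_i=x_i\gamma_i(\partial_{i1},\partial_{i2})^{\mathsf T}$, without summation. Then $(Q_1,Q_2)^{\mathsf T}=\epsilon(b_1+b_2+b_3)$. In particular, $Q_1$ and $Q_2$ are independent, so $w=Q_1Q_2\Pi\ne0$.

By definition, $u_{ij}=Q_1Q_2\hat u_{ij}\Pi$ and $v_{ij}=Q_1Q_2\hat v_{ij}\Pi$, where $\hat u_{ij},\hat v_{ij}$ are quadratic in the $\partial_{ia}$. A family of such elements is independent exactly when the corresponding quadratic elements are independent modulo $Q_1,Q_2$. In this quotient, the quadratic elements have the basis
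$$A_i=b_i^{\mathsf T}\epsilon\,b_i,\qquad B_i=b_1^{\mathsf T}\epsilon\gamma_ib_2=b_2^{\mathsf T}\epsilon\gamma_ib_3=b_3^{\mathsf T}\epsilon\gamma_ib_1\qquad(i=1,2,3).$$
Using $\gamma_i^{\mathsf T}\epsilon=-\epsilon\gamma_i$ and $2b_1^{\mathsf T}\epsilon b_2=A_3-A_1-A_2$, we find
$$\hat u_{33}=\frac{A_3}{x_3^2},\qquad\hat u_{12}=-\frac{B_3}{x_1x_2},\qquad\hat v_{33}=\frac{2x_3}{x_1x_2}(A_1+A_2-A_3),\qquad\hat v_{12}=\frac{4B_3}{x_3},\tag{5.6}$$
together with the cyclic permutations of these formulas. So the six $u_{ij}$ are independent at this point, and so are the six $v_{ij}$.

Modulo $t$, the elements $1,\delta$ contain no odd variables, the $u_{ij},v_{ij}$ are quadratic in them, and $w,\delta w$ are quartic. Hence each of the families
$$\{1,\ u_{ij},\ w\},\qquad\{\delta,\ v_{ij},\ \delta w\}$$
is independent at one point, and therefore over $\mathbb C[X]$. Under $X\mapsto-X$, the first family and the $s_{ij}$ are even, while the second family is odd. All sixteen elements are thus independent over $\mathbb C[s_{ij}]$ modulo $t$. This proves the basis statement in (1) for $\mathcal A'$.

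For (2), the functions $\sum x_i^2$, $x_1x_2x_3$ and $\sum x_i^4$ are algebraically independent. By (5.6), the quadratic elements corresponding to $\operatorname{tr}u$, $\operatorname{tr}(su)$ and $\operatorname{tr}v$ have the same span as
$$\sum_ix_i^{-2}A_i,\qquad\sum_iA_i,\qquad\sum_ix_i^2A_i.$$
When the $x_i^2$ are distinct, these are independent by Vandermonde's determinant. Together with $1$ and $w$, they give the required five independent elements. This proves (2) for $\mathcal A'$.

It remains to show $\mathcal A=\mathcal A'$. Independence modulo $t$ gives $\mathcal A'\cap tP=t\mathcal A'$. If $F\in\mathcal A$, then $F$ is $\mathrm{SL}_2$-invariant by (5.2), since $t$ is not a zero divisor. Hence $tF=DF\in\mathcal A'\cap tP$, and $F\in\mathcal A'$. This completes the proof of Theorem 4. ∎

## References

[Ab] S. Abeasis, *Gli ideali GL(V)-invarianti in S(S²V)*, Rend. Mat. (6) 13 (1980).

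[A1] S. Alesker, *Description of translation invariant valuations on convex sets with solution of P. McMullen's conjecture*, Geom. Funct. Anal. 11 (2001).

[A2] S. Alesker, *Hard Lefschetz theorem for valuations, complex integral geometry, and unitarily invariant valuations*, J. Differential Geom. 63 (2003).

[A3] S. Alesker, *Theory of valuations on manifolds*. I: Israel J. Math. 156 (2006). II: Adv. Math. 207 (2006). III (with J. H. G. Fu): Trans. Amer. Math. Soc. 360 (2008). IV: Lecture Notes in Math. 1910 (2007).

[B1] A. Bernig, *A product formula for valuations on manifolds with applications to the integral geometry of the quaternionic line*, Comment. Math. Helv. 84 (2009).

[B2] A. Bernig, *A Hadwiger-type theorem for the special unitary group*, Geom. Funct. Anal. 19 (2009); *Integral geometry under G₂ and Spin(7)*, Israel J. Math. 184 (2011).

[B3] A. Bernig, *Invariant valuations on quaternionic vector spaces*, J. Inst. Math. Jussieu 11 (2012); arXiv:1005.3654.

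[BB] A. Bernig, L. Bröcker, *Valuations on manifolds and Rumin cohomology*, J. Differential Geom. 75 (2007).

[BF1] A. Bernig, J. H. G. Fu, *Convolution of convex valuations*, Geom. Dedicata 123 (2006).

[BF2] A. Bernig, J. H. G. Fu, *Hermitian integral geometry*, Ann. of Math. 173 (2011).

[BFS] A. Bernig, J. H. G. Fu, G. Solanes, *Integral geometry of complex space forms*, Geom. Funct. Anal. 24 (2014).

[BFSW] A. Bernig, J. H. G. Fu, G. Solanes, T. Wannerer, *The Weyl tube theorem for Kähler manifolds*, arXiv:2209.05806.

[BH] A. Bernig, D. Hug, *Kinematic formulas for tensor valuations*, J. Reine Angew. Math. 736 (2018).

[BS] A. Bernig, G. Solanes, *Kinematic formulas on the quaternionic plane*, Proc. London Math. Soc. 115 (2017).

[F1] J. H. G. Fu, *Kinematic formulas in integral geometry*, Indiana Univ. Math. J. 39 (1990).

[F2] J. H. G. Fu, *Structure of the unitary valuation algebra*, J. Differential Geom. 72 (2006).

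[FK] J. Faraut, A. Korányi, *Function spaces and reproducing kernels on bounded symmetric domains*, J. Funct. Anal. 88 (1990).

[FW] D. Faifman, T. Wannerer, *The Fourier transform on valuations is the Fourier transform*, arXiv:2309.07048.

[GHW] P. Goodey, D. Hug, W. Weil, *Kinematic formulas for area measures*, arXiv:1507.03353.

[GW] R. Goodman, N. Wallach, *Symmetry, Representations, and Invariants*, Springer, 2009.

[KW] J. Kotrbatý, T. Wannerer, *Integral geometry on the octonionic plane*, arXiv:2209.14979.

[SoW] G. Solanes, T. Wannerer, *Integral geometry of exceptional spheres*, arXiv:1708.05861.

[SW] R. Schneider, W. Weil, *Stochastic and Integral Geometry*, Springer, 2008.

[T] F. Trèves, *Topological Vector Spaces, Distributions and Kernels*, Academic Press, 1967.

[Z] M. Zähle, *Integral and current representation of Federer's curvature measures*, Arch. Math. 46 (1986).
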